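# Minimal graphs with zero boundary values: the asymptotic angle is at least π, and the growth can be arbitrarily fast

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar open set carrying a positive minimal graph with zero boundary values has asymptotic angle at least π. The proof gives a sharp integral form of Nitsche's sector theorem, with no hypothesis on topology, boundary regularity or growth. We also show that such graphs obey no upper growth bound, even when the domain is bounded by a single analytic arc. This disproves the exponential growth conjecture. A known curvature estimate needed in the first proof is reproved using Mazet's lines of divergence.

## 1. Introduction

A *solution* is a pair $(D,u)$, where $D\subset\mathbb R^2$ is open and nonempty, $u\in C^2(D)\cap C(\overline D)$, and
$$
\operatorname{div}\frac{Du}{\sqrt{1+|Du|^2}}=0\ \text{ and }\ u>0\ \text{ in }D,\qquad u=0\ \text{ on }\partial D .
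$$
We extend $u$ by zero. Let $M(r)=\max_{|x|\le r}u$, and let $\Theta(r)$ be the angular measure of $D\cap\{|x|=r\}$. The *asymptotic angle* of $D$ is $\beta=\limsup_{r\to\infty}\Theta(r)$.

### Two problems and the known results

**How narrow can $D$ be?** Nitsche [N, p. 256] showed that $D$ cannot lie in a sector of opening less than $\pi$. The problem is whether $\beta\ge\pi$ always holds.

- Spruck [Sp] proved this under decay assumptions on the gradient and the curvature.
- Weitsman [W1] proved that $u$ has order at least $\pi/\beta$ when $\partial D$ is a single piecewise differentiable arc, assuming $\beta\ge\pi$.
- Tkachev [T] obtained the lower bound $2$ for the logarithmic mean of $\Theta$, when $\mathbb R^2\setminus\overline D$ has an unbounded component.
- Li and Wu [LiW] proved Meeks' conjecture that at most two solutions can have disjoint domains. Their general estimate has threshold $(\frac32-\frac2{\sqrt6})\pi\approx0.68\pi$. They reach the threshold $\pi$ under sublinear growth.

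Qiu and Yin [QY] proved Meeks' conjecture in every dimension. Their argument compares two disjoint graphs, whereas the problem above concerns a single graph.

**How fast can $u$ grow?** The horizontal catenoid $u=(\cosh^2x_1-x_2^2)^{1/2}$ grows exponentially. Weitsman conjectured that solutions grow at most exponentially (see [W1] and [LuW]). He proved this for domains that lie in a half-plane and are bounded by a Jordan arc [W2].

### New results

**Theorem A.** *Let $(D,u)$ be a solution, $x_0\in D$ and $R>z_0:=u(x_0)$. Then*
$$
\frac1\pi\int_{B_R(x_0)\setminus D}\frac{dy}{|y-x_0|^2+z_0^2}\ \le\ 1+\log\frac{\min\{R,\ \sup_{B_{2R}(x_0)}u\}}{z_0}. \tag{1}
$$
*Consequently there is $C=C(u)$ such that, for all large $R$,*
$$
\int_1^R\big(\pi-\Theta(r)\big)\frac{dr}r\ \le\ C+\pi\log\min\Big\{1,\frac{M(R)}R\Big\}. \tag{2}
$$
*In particular,*
$$
\beta\ \ge\ \liminf_{R\to\infty}\frac1{\log R}\int_1^R\Theta(r)\frac{dr}r\ \ge\ \pi .
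$$

Half-planes show that $\pi$ is optimal. Part (i) below shows that the integral in (2) is also the right one.

**Corollary B.**

(i) *Let $\psi:[1,\infty)\to(0,1]$ be nonincreasing. The set $\Omega_\psi=\{re^{i\theta}:r>1,\ |\theta|<\frac\pi2-\psi(r)\}$ contains the domain of a solution if and only if $\int_1^\infty\psi(r)\,dr/r<\infty$.*

(ii) *If two solutions have disjoint domains, then $\int_1^\infty(2\pi-\Theta_1-\Theta_2)\,dr/r<\infty$, and $\liminf_{r\to\infty}M_i(r)/r>0$ for $i=1,2$.*

Part (ii) sharpens the planar theorems of [LiW] and [QY]: two disjoint domains leave uncovered only a set of finite logarithmic area.

**Theorem C.** *For every function $\omega:(0,\infty)\to(0,\infty)$ there is a solution with $M(r_j)\ge\omega(r_j)$ along a sequence $r_j\to\infty$. Its domain is simply connected and bounded by one properly embedded real-analytic arc.*

### Method

Mazet [M, §3] studies sequences of graphs whose gradients blow up at a point. Curvature estimates give a limit surface. The vertical component of its normal is nonnegative and superharmonic, so it vanishes identically. The limit is therefore a vertical cylinder over a *line of divergence*, which is straight for minimal graphs.

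In §2 we use this argument to give a short proof of a sharp curvature estimate due to Li and Wu. In §3 we combine that estimate with a new subharmonic potential of the complement of $D$, and prove Theorem A. In §5 we prove Theorem C by a repeated gluing construction, in which a line of divergence appears in the limit at a controlled distance from the origin.

## 2. Lines of divergence and the curvature estimate

Write points of $\mathbb R^3$ as $X=(x,z)$. Let $\Sigma$ be the graph of $u$ over $D$. It is a closed subset of $\{z>0\}$. Let $N$ be its upward unit normal, $\nu=N\cdot e_3>0$, and $\pm\kappa$ its principal curvatures, with $\kappa\ge0$. The operators $\nabla$ and $\Delta$ are those of $\Sigma$. We use the classical identities
$$
\Delta z=0,\quad|\nabla z|^2=1-\nu^2,\quad\Delta\nu=-2\kappa^2\nu,\quad|\nabla\nu|^2=\kappa^2(1-\nu^2), \tag{3}
$$
and $\Delta\log\kappa=-2\kappa^2$ where $\kappa>0$.

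Lemma 1 and the convexity used in Lemma 2 are due to Li and Wu [LiW, Lemmas 2.1 and 2.3]. They prove Lemma 1 with the Omori–Yau principle.

**Lemma 1.** *On $\Sigma$ we have $z\kappa\le\nu$.*

*Proof.* Put $Q=z\kappa/\nu$. Where $Q>0$, the identities above give
$$
\Delta\log Q=(1-\nu^2)(Q^2-1)/z^2. \tag{4}
$$
Suppose that $Q^*=\sup Q\in(1,\infty]$, and choose $X_j$ with $Q(X_j)\to Q^*$. Horizontal translations and dilations preserve $Q$. Use them to move $X_j$ to $p=(0,0,1)$, and call the resulting graphs $\Sigma_j$.

Minimal graphs are stable, so Schoen's estimate [Sc] gives $z\kappa\le C$ with $C$ universal. Around each of its points, $\Sigma_j$ therefore contains a graph over a tangent disc of radius $cz$, with uniform scale-invariant estimates. Along a subsequence, these pieces around $p$ converge smoothly to a minimal disc on which $\nu\ge0$ and $\Delta\nu\le0$. On this disc either $\nu>0$ or $\nu\equiv0$.

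Suppose $\nu>0$. Then $Q$ attains the maximum $Q^*>1$ at $p$. By (4) and the strong maximum principle, $Q$ is constant near $p$. Then (4) forces $\nu\equiv1$ there, so $\kappa=0$ and $Q=0$, a contradiction.

Suppose $\nu\equiv0$. By (3), the disc lies in a vertical half-plane $\Pi=\text{line}\times(0,\infty)$. Repeat the argument along chains of overlapping discs and take a diagonal subsequence. Since $\Pi$ is simply connected, $\Sigma_j$ contains normal graphs through $p$ over an exhaustion of $\Pi$, and these converge smoothly to $\Pi$ on compact sets.

The positive functions $v_j=\nu/\nu(p)$ on $\Sigma_j$ solve $\Delta v_j+2\kappa^2v_j=0$. By Harnack's inequality and elliptic estimates, a subsequence converges in $C^1_{\rm loc}$ to a positive harmonic function $v$ on $\Pi$ with $v(p)=1$. Every positive harmonic function on a half-plane satisfies $z|\nabla v|\le v$. Hence, by (3),
$$
Q^*=\lim_j\frac{|\nabla v_j(p)|}{\sqrt{1-\nu(p)^2}}=|\nabla v(p)|\le1,
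$$
again a contradiction. ∎

For $X\in\Sigma$ and $y\in\mathbb R^2$, put
$$
w=X-(y,0),\qquad \ell=w\cdot N(X).
$$

**Lemma 2.** *If $y\notin D$, then $\nu|w|^2\ge2z\ell$.*

*Proof.* Let $\Psi=(|x|^2+u^2)/2$. In $D$ we have $|D^2u(\xi,\xi)|\le(\kappa/\nu)\big(|\xi|^2+(Du\cdot\xi)^2\big)$. Lemma 1 therefore gives
$$
D^2\Psi=I+Du\otimes Du+uD^2u\ge0 .
$$

In fact $\Psi$ is convex on $\mathbb R^2$. Otherwise, on some segment and for some affine function $a$, the function $\Psi-a$ vanishes at the ends and has a positive maximum. Consider the first maximum point. It is not in $D$, because a convex function is constant near a local maximum. It is not outside $D$ either, because the strictly convex function $|x|^2/2-a\le\Psi-a$ would then have a local maximum there.

For $x\in D$ and $y\notin D$, the inequality $\Psi(y)\ge\Psi(x)+D\Psi(x)\cdot(y-x)$ reads
$$
|x-y|^2+u^2\ge2u\big(u+Du\cdot(y-x)\big),
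$$
with $u$ and $Du$ evaluated at $x$. The left side is $|w|^2$ and the right side is $2z\ell/\nu$. ∎

Geometrically, $D$ contains the disc of radius $u/\nu$ centred at $x+uDu$. When the gradient blows up, this disc becomes a half-plane bounded by the line of divergence.

## 3. A subharmonic potential

**Proposition 3.** *Let $S\subset\mathbb R^2\setminus D$ be bounded and measurable, and put*
$$
\Phi(X)=\log z+\frac1\pi\int_S\frac{dy}{|X-(y,0)|^2}.
$$
*Then $z\Phi$ is subharmonic on $\Sigma$.*

*Proof.* For fixed $y$ we have
$$
\Delta|w|^2=4,\qquad \big|\nabla|w|^2\big|^2=4(|w|^2-\ell^2),\qquad \nabla z\cdot\nabla|w|^2=2(z-\nu\ell).
$$
Therefore
$$
k(y):=\Delta\frac z{|w|^2}=z\Big(\frac4{|w|^4}-\frac{8\ell^2}{|w|^6}\Big)-\frac{4(z-\nu\ell)}{|w|^4}=\frac{4\ell\,(\nu|w|^2-2z\ell)}{|w|^6}.
$$

Now fix $X$ and let $y$ vary. On $\{\ell<0\}$ we have $k<0$. On $S\cap\{\ell\ge0\}$ we have $k\ge0$, by Lemma 2. Hence
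$$
\int_Sk\,dy\ \ge\ \int_{\{\ell<0\}}k\,dy. \tag{5}
$$

We claim that the right side equals $-\pi(1-\nu^2)/z$. If $\nu=1$, the set $\{\ell<0\}$ is empty and the claim holds. Otherwise we may assume, after a horizontal motion and a dilation, that $X=(0,0,1)$ and $N=(-\sin\theta,0,\cos\theta)$ with $0<\theta<\pi/2$. Then $\nu=\cos\theta$ and $\ell=y_1\sin\theta+\cos\theta$. With $a=(1+y_1^2)^{1/2}$,
$$
\int_{\mathbb R}\frac{dy_2}{|w|^4}=\frac\pi{2a^3},\qquad\int_{\mathbb R}\frac{dy_2}{|w|^6}=\frac{3\pi}{8a^5},\qquad\int_{\mathbb R}k\,dy_2=\pi\Big(\frac{2\nu\ell}{a^3}-\frac{3\ell^2}{a^5}\Big).
$$
Substitute $y_1=-\cot t$ with $0<t<\theta$. Then $a=1/\sin t$ and $\ell=-\sin(\theta-t)/\sin t$, so
$$
\begin{aligned}
\int_{\{\ell<0\}}k\,dy&=-\pi\int_0^\theta\big(2\nu\sin(\theta-t)+3\sin^2(\theta-t)\sin t\big)\,dt\\
&=-\pi\big(2\nu(1-\nu)+(1-\nu)^2\big)=-\pi(1-\nu^2).
\end{aligned}
$$
This proves the claim. Since $\Delta(z\log z)=(1-\nu^2)/z$ by (3), inequality (5) gives $\Delta(z\Phi)\ge0$. ∎

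The extremal-set step (5) is in the spirit of the Ahlfors–Beurling estimate for the Cauchy transform of a set [AB].

**Proof of Theorem A.** Take $S=B_R(x_0)\setminus D$ and $c=1+\log\min\{R,\sup_{B_{2R}(x_0)}u\}$. Consider the subharmonic function $z(\Phi-c)$ on the bounded set
$$
\Sigma'=\Sigma\cap\{|x-x_0|<2R,\ z<R\}.
$$
On the boundary of $\Sigma'$ in $\Sigma$ we have $|w|\ge R$ for all $y\in S$. So $\Phi\le\log z+1\le c$ there. Throughout $\Sigma'$ we have $\Phi\le\log z+\log(1+9R^2/z^2)$. So the positive part of $z(\Phi-c)$ tends to zero uniformly as $z\to0$.

The maximum principle gives $\Phi\le c$ on $\Sigma'$. At the point $(x_0,z_0)$ this is (1).

For $|y|>1$, the kernel in (1) differs from $|y|^{-2}$ by $O(|y|^{-3})$. Also, the integral of $|y|^{-2}$ over $B_R(0)\setminus B_{R/4}(x_0)$ stays bounded as $R\to\infty$. Applying (1) with radius $R/4$ thus gives, for large $R$,
$$
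\int_1^R(2\pi-\Theta)\frac{dr}r\le C+\pi\log\min\{R,M(R)\}.
$$
Subtracting $\pi\log R$ gives (2). The last assertion follows on dividing (2) by $\log R$. ∎

**Proof of Corollary B(ii).** Add the two inequalities (2). The resulting integrand $2\pi-\Theta_1-\Theta_2$ is nonnegative, and both logarithms are nonpositive. So the integral is bounded above and both logarithms are bounded below. ∎

## 4. Parametrized solutions

We use the Weierstrass representation on $\mathbb H=\{\zeta=s+it:s>0\}$ with height $s$, as in [W2, LuW]. Let $\mathcal A$ be the algebra of functions holomorphic in $\mathbb H$ and continuous on $\overline{\mathbb H}\cup\{\infty\}$. For $h=b+i\varphi\in\mathcal A$, put
$$
f_h(\zeta)=\frac12\int_0^\zeta e^{h}\,d\zeta-\frac12\,\overline{\int_0^\zeta e^{-h}\,d\zeta},\qquad\gamma_h(t)=f_h(it).
$$
Then
$$
df_h=e^{i\varphi}(\sinh b\,ds+i\cosh b\,dt),\qquad\gamma_h'=ie^{i\varphi}\cosh b. \tag{6}
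$$
The map $(f_h,s)$ is harmonic and conformal, so it is a minimal immersion. Where $b>0$, the map $f_h$ is an orientation-preserving local diffeomorphism.

We use two elementary facts.

- **(F1)** The curve $\gamma_h$ is injective on any interval where $|\varphi-\varphi_*|\le\pi/2$ for a constant $\varphi_*$. Indeed, a double point would force $\cos(\varphi-\varphi_*)\equiv0$ between its two parameters. Then $\varphi$ would be constant there, which is impossible on a loop.
- **(F2)** A local diffeomorphism $\mathbb H\to\mathbb C$ that is a locally uniform limit of continuous injections is injective. This follows from the stability of the local degree.

**Lemma 4.** *Let $h\in\mathcal A$ have $b\ge0$ and $b(\infty)>0$, and suppose $\gamma_h$ is injective. Then $f_h$ is a proper injection of $\overline{\mathbb H}$, and it maps $\mathbb H$ onto a component $D$ of $\mathbb C\setminus\gamma_h(\mathbb R)$. The function $u=\operatorname{Re}f_h^{-1}$ is a solution on $D$.*

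*Proof.* We have $b>0$ in $\mathbb H$. By (6), $f_h(\zeta)=\Lambda\zeta+o(|\zeta|)$ for a real-linear map $\Lambda$ of positive determinant. So $f_h$ is proper, and $\gamma_h$ is a Jordan curve through $\infty$.

On each complementary component, the number of preimages is constant and equals the degree. For large $r$, comparison with $\Lambda$ shows that the degree is $1$ at $\Lambda r$ and $0$ at $-\Lambda r$. Thus one component is covered once and the other is omitted. Since $f_h$ is open on $\mathbb H$, no point of $\mathbb H$ maps to the curve. ∎

**Proof of Corollary B(i).** If $D\subset\Omega_\psi$, then $\pi-\Theta\ge2\psi$, so the integral converges by (2).

Conversely, choose $T\ge1$ with $48\int_T^\infty\psi(a)\,da/a\le\frac12$, and set
$$
h(\zeta)=1+48\int_T^\infty\frac{\psi(a)}{a+\zeta}\,da .
$$
Then $h\in\mathcal A$, $1\le b\le\frac32$ and $|\varphi|\le\frac12$. By (6), $\gamma_h$ is a graph over the imaginary axis, symmetric about the real axis, and $|t|\le|\gamma_h(t)|\le3|t|$. Lemma 4 gives a solution on the region $D$ to its right.

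For $t>0$ we have $\varphi(it)<0$. For $t\ge2T$,
$$
-\varphi(it)\ge48\,\psi(t)\int_{t/2}^t\frac{t\,da}{a^2+t^2}\ge12\,\psi(t).
$$
Hence, for $t\ge4T$,
$$
\operatorname{Re}\gamma_h(t)\ge3t\,\psi(t)\ge|\gamma_h(t)|\,\psi(|\gamma_h(t)|).
$$
So $\gamma_h(t)\in\Omega_\psi$ for $|t|\ge4T$. Translations to the right map $\Omega_\psi$ into itself, and they eventually carry any compact set into it. A translate of $D$ therefore lies in $\Omega_\psi$. ∎

Call $h\in\mathcal A$ *good* if $\inf\operatorname{Re}h>0$ and $\gamma_h$ is injective.

**Lemma 5.** *Let $h$ be good and $\rho>0$. For every sufficiently large $T$ there is $\varepsilon>0$ with the following property. Suppose that $g\in\mathcal A$, that $I\supset[-T,T]$ is an interval, and that*
$$
|g-h|<\varepsilon\ \text{ on }i[-T,T],\qquad|\operatorname{Im}(g-h)|<\varepsilon\ \text{ on }iI .
$$
*Then $\gamma_g$ is injective on $I$, and $|\gamma_g(t)|>\rho$ for $t\in I$ with $|t|\ge T$.*

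*Proof.* Let $Y$ be the linear coordinate in the direction $ie^{i\varphi(\infty)}$. Choose $T_0$ such that $|\varphi(it)-\varphi(\infty)|\le\pi/6$ for $|t|\ge T_0$. If $\varepsilon\le\pi/6$, then $(Y\circ\gamma_g)'\ge\frac12$ on $I\setminus[-T_0,T_0]$.

For large $T$ we have $\pm Y(\gamma_h(\pm T))>\rho+\max_{[-T_0,T_0]}|Y\circ\gamma_h|$. For small $\varepsilon$, the curve $\gamma_g$ is $C^1$-close to $\gamma_h$ on $[-T,T]$. It is then injective there and satisfies the same two inequalities. Monotonicity of $Y\circ\gamma_g$ on the two tails gives both conclusions. ∎

## 5. Arbitrarily fast growth

### 5.1. A graph whose boundary touches itself

We first build a graph whose boundary has a double point, at which one sheet has finite slope and the other is vertical. We do this by growing a thin spike, a device similar to the exposing of boundary points in [FW].

**Lemma 6.** *There are $m\in\mathcal A$ with $\operatorname{Re}m\ge0$ and $\operatorname{Re}m(\infty)>0$, a compact interval $E\ni0$, and $\tau_1\in\mathbb R$, such that:*

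(a) *$f_m$ is injective on $\mathbb H$;*

(b) *$\operatorname{Re}m>0$ on $iE$, and whenever $\gamma_m(t)=\gamma_m(t')$ with $t\ne t'$, one of $t,t'$ lies in $E$;*

(c) *$\gamma_m(\tau_1)=\gamma_m(0)=0$ and $\operatorname{Re}m(i\tau_1)=0$.*

*Proof.* **Step 1: a notch.** The function $q(\zeta)=\zeta/(1+\sqrt{1+\zeta^2})$ maps $\mathbb H$ conformally onto the right half of the unit disc. It maps $[-i,i]$ onto the diameter, and $\operatorname{Im}q(it)$ is odd and increasing on $[-1,1]$. Let $\mu$ be the automorphism of $\mathbb H$ with $\mu(it)=i(2t-1)/(2-t)$, and put $p=\frac\pi2\,q\circ\mu\in\mathcal A$.

Then $\operatorname{Re}p\ge0$, $\operatorname{Re}p(\infty)>0$ and $|\operatorname{Im}p|\le\pi/2$. On $[-i,i]$ we have $\operatorname{Re}p=0$, and $\varphi(t)=\operatorname{Im}p(it)$ increases strictly from $-\pi/2$ to $\pi/2$. Thus $\operatorname{Im}\gamma_p$ is strictly increasing on $\mathbb R$, and $\gamma_p([-1,1])$ is a strictly convex arc.

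Since $(2t-1)/(2-t)<t$ on $(-1,1)$, we have
$$
\operatorname{Re}\big(\gamma_p(1)-\gamma_p(-1)\big)=-\int_{-1}^1\sin\varphi\,dt>0 .
$$
So the downward vertical ray from $\gamma_p(1)$ crosses the arc transversally at an interior point. The same holds for the normal ray from $\gamma_p(t_0)$ in the direction $-e^{i\varphi(t_0)}$, if $t_0<1$ is close to $1$. The resulting chord, slightly extended, meets $\gamma_p$ nowhere else. This follows from convexity and the monotonicity of $\operatorname{Im}\gamma_p$.

Translate the parameter so that $t_0=0$, and add an imaginary constant to $p$ so that $p(0)=0$. There are now $L,\lambda_0>0$ and $t_*\ne0$ with these properties:

- The segment $[-L-\lambda_0,0]$ meets the injective curve $\gamma_p$ only at $\gamma_p(0)=0$ and $\gamma_p(t_*)=-L$. The crossing at $-L$ is transversal.
- $\operatorname{Re}p(it)=0$ for $t$ near $0$ and near $t_*$. By reflection, $p$ is analytic near $0$ and $it_*$.

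**Step 2: a spike.** Fix a smooth function $0\le\chi\le1$ with compact support in $\mathbb R\setminus\{0\}$. Choose it so that $\chi=1$ and $\operatorname{Re}p(it)=0$ on a compact interval $J$ with $t_*$ in its interior. For small $\varepsilon>0$ and $\lambda\in[0,L+\lambda_0]$, put $\eta=e^{-2\lambda/\varepsilon}$ and
$$
\sigma(\zeta)=\log\Big(1+\frac\varepsilon{\zeta+\eta}\Big),\qquad k(\zeta)=\frac1\pi\int_{\mathbb R}\frac{\chi(t)\operatorname{Re}\sigma(it)}{\zeta-it}\,dt,\qquad m_\lambda=p+\sigma-k .
$$
All estimates below are uniform in $\lambda$.

We have $\operatorname{Re}\sigma>0$ and $\operatorname{Re}k(it)=\chi(t)\operatorname{Re}\sigma(it)$. The density defining $k$ is $O(\varepsilon)$ in $C^2$, so $k$ and $k'$ are $O(\varepsilon)$ on $\overline{\mathbb H}$. Hence $m_\lambda\in\mathcal A$, $\operatorname{Re}m_\lambda\ge0$ and $\operatorname{Re}m_\lambda(\infty)>0$. Moreover, $\operatorname{Re}m_\lambda(it)$ vanishes on $J$ and is positive where $\chi=0$.

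Let $\Gamma_\lambda$ be the translate of $\gamma_{m_\lambda}$ with $\Gamma_\lambda(t_*)=-L$. As $\varepsilon\to0$, we have $m_\lambda\to p$ uniformly away from $0$, and $e^{-m_\lambda}$ stays bounded. On the imaginary axis,
$$
e^{m_\lambda}=e^p+e^{-k(0)}\frac\varepsilon{\eta+it}+O(\varepsilon).
$$
Integrating gives, locally uniformly in $t$,
$$
\Gamma_\lambda(t)=\gamma_p(t)+\tfrac\varepsilon2\log|\eta+it|+o(1). \tag{7}
$$
The middle term has minimum $-\lambda$, attained at $t=0$. It tends to zero locally uniformly on $t\neq0$. So $\Gamma_\lambda$ follows $\gamma_p$, with an added spike along $[-\lambda,0]$.

The spike does not meet itself. Indeed,
$$
|\operatorname{Im}\sigma(it)|=\arctan\frac{\varepsilon|t|}{t^2+\eta^2+\varepsilon\eta}\le\frac\pi2-\arctan\frac{|t|}\varepsilon ,
$$
while $|(p-k)(it)-(p-k)(0)|\le C|t|$ near $0$. Fix a small interval $E=[-a,a]$, disjoint from the support of $\chi$, with $Ca\le\pi/4$. For small $\varepsilon$ we have $C|t|\le\arctan(|t|/\varepsilon)$ on $E$. By (F1), $\Gamma_\lambda$ is injective on $E$.

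**Step 3: first contact.** We claim that, for small $\varepsilon$, every double point of every $\Gamma_\lambda$ has one parameter in $E$ and the other in $J$.

To see this, take a sequence of double points with $\varepsilon\to0$ whose parameters converge in $[-\infty,\infty]$. The two limits are distinct: at $0$ this follows from Step 2, and elsewhere from (F1). They are finite, since the two ends of the curves go to infinity in nearly opposite directions, uniformly. By (7) and Step 1, the limits are $0$ and $t_*$. This proves the claim.

The same argument shows that $\Gamma_0$ is injective for small $\varepsilon$. On the other hand, $\Gamma_{L+\lambda_0}$ is not injective, because by (7) its spike crosses the transversal arc through $-L$.

Fix such an $\varepsilon$. By the claim, the set of $\lambda$ for which $\Gamma_\lambda$ has a double point is closed. Let $\lambda_1>0$ be its least element, and put $m=m_{\lambda_1}$. Lemma 4, applied for $\lambda<\lambda_1$, and (F2) give (a). The claim gives (b), and also a double point with one parameter in $E$ and the other in $J$. Translating the first parameter to $0$ gives (c). ∎

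There are $c_0>0$ and a neighbourhood $\mathcal N$ of $iE$ such that
$$
|f_m(\xi')-f_m(\xi)|\ge c_0\operatorname{Re}\xi\qquad\text{if }\ \xi\in\mathcal N\cap\mathbb H,\ \ \xi'\in\mathbb H,\ \ |\xi'-\xi|\ge\operatorname{Re}\xi . \tag{8}
$$
Indeed, $(df_m)^{-1}$ is bounded near $iE$. So the image of the disc of radius $\operatorname{Re}\xi$ about $\xi$ contains the disc of radius $c_0\operatorname{Re}\xi$ about $f_m(\xi)$. Now (8) follows from (a).

### 5.2. Inserting a line of divergence

We insert a given graph into a greatly enlarged copy of this model, on the sheet of finite slope at the double point. As the enlargement tends to infinity, the other sheet becomes a vertical half-plane at bounded distance. This is why $\delta$ in the next lemma does not depend on $K$.

**Lemma 7.** *Let $h$ be good and $\rho>0$. For every sufficiently large $T$ and every $\varepsilon>0$, there is $\delta>0$ with the following property. For every $K>0$ there is a good $\tilde h$ such that, in $\overline{\mathbb H}$:*

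(i) *$|\tilde h-h|<\varepsilon$ for $|\zeta|\le T$;*

(ii) *$|f_{\tilde h}|>\rho$ for $|\zeta|\ge T$;*

(iii) *$|f_{\tilde h}(\zeta_*)|<\delta$ at some point with $\operatorname{Re}\zeta_*=K$.*

*Proof.* Take $T$ so large that Lemma 5 applies and $|f_h|>\rho+1$ on $|\zeta|=T$. Decrease $\varepsilon$ so that Lemma 5 holds with this $\varepsilon$, and so that (i) implies $|f_{\tilde h}-f_h|<1$ for $|\zeta|\le T$.

**Step 1: matching at infinity.** We construct $g\in\mathcal A$ with $\inf\operatorname{Re}g>0$ such that
$$
|g-h|<\varepsilon/2\ \text{ for }|\zeta|\le T,\qquad|\operatorname{Im}(g-h)|<\varepsilon/2\ \text{ everywhere},
$$
$$
\operatorname{Re}g(\infty)=\operatorname{Re}m(0),\qquad|g(\zeta)-g(\infty)|\le C(1+|\zeta|)^{-2}. \tag{9}
$$
Let $d=\operatorname{Re}m(0)-\operatorname{Re}h(\infty)$, and add to $h$ the function
$$
\frac d{\log S}\,\log\frac{1+\zeta/S}{1+\zeta/S^2}.
$$
Its value at infinity is $d$, and its real part lies between $0$ and $d$. As $S\to\infty$, it tends to zero on bounded sets, and its imaginary part tends to zero uniformly. For large $S$, the sum has all the required properties except the decay in (9).

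Approximate the sum uniformly by a polynomial in $1/(1+\zeta)$ with the same value at infinity. This is possible because polynomials are dense in the disc algebra. If $c/\zeta$ is the first-order term of the result at infinity, subtract $c/(\zeta+S')$ with $S'$ large. This gives $g$.

**Step 2: gluing.** Adding an imaginary constant to $m$ only rotates $f_m$, so we may assume $m(0)=g(\infty)$. For $A,R>0$, define
$$
h_R(\zeta)=g(\zeta)-g(\infty)+m\Big(\frac{\zeta+A}R\Big).
$$
Integrating along the segment $[0,\zeta]$ and using (9), we get
$$
\Big|f_{h_R}(\zeta)-R\Big[f_m\Big(\frac{\zeta+A}R\Big)-f_m\Big(\frac AR\Big)\Big]\Big|\le C_0, \tag{10}
$$
with $C_0$ independent of $\zeta$, $A$ and $R$. Fix $A$ with $c_0A>2C_0+\rho$, and put
$$
\delta=C_0+A\sinh\operatorname{Re}m(0)+1 .
$$
We show that $\tilde h=h_R$ works for all large $R$.

Choose $a>0$ such that $|m(\xi)-m(0)|<\frac12\min\{\varepsilon,\inf\operatorname{Re}g\}$ for $|\xi|\le2a$. Take $R$ with $aR\ge\max\{A,T\}$. Then (i) holds, and $\operatorname{Re}h_R>0$ for $|\zeta|\le aR$. By Lemma 5,
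$$
\gamma_{h_R}\text{ is injective on }[-aR,aR],\qquad|\gamma_{h_R}(t)|>\rho\ \text{ for }T\le|t|\le aR. \tag{11}
$$

Harnack's inequality in $\mathbb H$ gives $\operatorname{Re}m(\xi)\ge c\operatorname{Re}\xi/(1+|\xi|)^2$. For $|\zeta|\ge aR$ and large $R$, this yields
$$
\operatorname{Re}h_R(\zeta)\ge(c'AR-C)|\zeta|^{-2}>0 .
$$
Since $h_R(\infty)=m(\infty)$, we conclude that $\inf\operatorname{Re}h_R>0$.

**Step 3: injectivity.** Suppose that $\gamma_{h_R}(t)=\gamma_{h_R}(t')$ with $t\ne t'$, along a sequence $R\to\infty$. Pass to a subsequence with $t/R\to\tau$ and $t'/R\to\tau'$ in $[-\infty,\infty]$.

The case $\tau=\tau'=0$ contradicts (11). If $\tau=\tau'\ne0$, the oscillation of $\operatorname{Im}h_R$ between $it$ and $it'$ tends to zero, which contradicts (F1).

So $\tau\ne\tau'$. Put $\xi=(A+it)/R$ and $\xi'=(A+it')/R$. By (10),
$$
|f_m(\xi)-f_m(\xi')|\le2C_0/R .
$$
Since $f_m(\xi)=\Lambda\xi+o(|\xi|)$ with $\Lambda$ invertible, both $\tau$ and $\tau'$ are finite. Hence $\gamma_m(\tau)=\gamma_m(\tau')$, and by Lemma 6(b) we may assume $\tau\in E$. Then (8) gives $c_0A\le2C_0$, contrary to the choice of $A$. Thus $h_R$ is good for large $R$.

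**Step 4: properties (ii) and (iii).** For $|t|\ge aR$, inequality (8) with $\xi=A/R$ and inequality (10) give $|\gamma_{h_R}(t)|\ge c_0A-C_0>\rho$. Together with (11) and (i), this shows that $|f_{h_R}|>\rho$ on the boundary of $G=\mathbb H\cap\{|\zeta|>T\}$.

By Lemma 4, the closed disc $\overline{B_\rho(0)}$ therefore misses the boundary of the open set $f_{h_R}(G)$. Its centre $f_{h_R}(0)$ is not in that set, so the whole disc misses it. This proves (ii).

Take $\zeta_*=K+iR\tau_1$. By Lemma 6(c) and (6), both $f_m$ and $\partial_sf_m$ vanish at $i\tau_1$. Hence, as $R\to\infty$,
$$
Rf_m\Big(\frac{K+A}R+i\tau_1\Big)\to0,\qquad R\,\Big|f_m\Big(\frac AR\Big)\Big|\to A\sinh\operatorname{Re}m(0).
$$
By (10), $|f_{h_R}(\zeta_*)|<\delta$ for large $R$. ∎

### 5.3. Proof of Theorem C

Start with the good function $h_0\equiv1$. We choose good functions $h_j$, radii $1\le T_j\uparrow\infty$, numbers $r_j\ge j$ and points $\zeta_j$ such that
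$$
|h_j-h_{j-1}|<2^{-j-1}\ \text{ for }|\zeta|\le T_j,\qquad\operatorname{Re}\zeta_j=\omega(r_j)+1,
$$
and, for every $1\le n\le j$,
$$
|f_{h_j}|>n\ \text{ for }|\zeta|\ge T_n,\qquad|f_{h_j}(\zeta_n)|<r_n. \tag{12}
$$

At step $j$, apply Lemma 7 to $h_{j-1}$ with $\rho=j$. Take $T_j\ge j$ larger than all earlier $T_n$ and $|\zeta_n|$. Take $\varepsilon<2^{-j-1}$ so small that the earlier strict inequalities persist on the compact set $\{|\zeta|\le T_j\}$. Outside that set they follow from (ii). The lemma supplies $\delta$. Put $r_j=\max\{\delta,j\}$, and only then choose $K=\omega(r_j)+1$.

The functions $h_j$ converge uniformly on bounded subsets of $\overline{\mathbb H}$ to a function $h$, holomorphic in $\mathbb H$, with $\operatorname{Re}h\ge0$ and $\operatorname{Re}h(1)\ge\frac12$. So $\operatorname{Re}h>0$ in $\mathbb H$. The limit $f=\lim f_{h_j}$ satisfies (6). It is therefore a local diffeomorphism of $\mathbb H$, and it is injective there by (F2). By (12), $f$ is proper on $\overline{\mathbb H}$ and $|f(\zeta_j)|\le r_j$.

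Set
$$
D=f(\{s>1\}),\qquad u=\operatorname{Re}f^{-1}-1 .
$$
Then $(D,u)$ is a solution. The domain $D$ is simply connected, and its boundary is the properly embedded analytic arc $f(\{s=1\})$. Finally,
$$
M(r_j)\ge u(f(\zeta_j))=\omega(r_j).\qquad∎
$$

Taking $\omega(r)=e^{r^2}$ disproves the exponential growth conjecture. It also shows that the half-plane hypothesis in the upper bound of [W2] cannot be dropped.
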